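\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\title{On two sequences of singular ball quotient surfaces\\ on the lines $K^2=9\chi-14$ and $K^2=9\chi-26$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Rito and Roulleau found a tower of singular ball quotients on the line $K^2=9\chi-18$, and showed by computer that its first five members are simply connected. We construct two new towers of singular ball quotients and determine, by hand, the fundamental group of every member. The first consists of simply connected surfaces on the line $K^2=9\chi-26$. The second lies on the closer line $K^2=9\chi-14$, and all its members have fundamental group $\ZZ/3$. From it we obtain infinitely many simply connected minimal symplectic $4$-manifolds with $c_1^2=9\chi_h-14$.
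\medskip

\noindent Keywords: surfaces of general type; ball quotients; crystallographic groups; fundamental groups.
\medskip

\noindent 2020 MSC: Primary 14J29; Secondary 20F36, 22E40, 57K43.
\end{abstract}

\section{Introduction}

A minimal surface of general type satisfies $K^2\le 9\chi$. In the case of equality it is covered by the unit ball $\BB\subset\CC^2$, so its fundamental group is infinite. It is an old problem to decide how near to this line a surface with finite, or trivial, fundamental group can be. Roulleau and Urz\'ua \cite{RU} showed that $K^2/\chi$ can tend to $9$ along simply connected surfaces, and Stipsicz \cite{St} had done the same for symplectic $4$-manifolds. In these examples the difference $9\chi-K^2$ is unbounded.

Rito and Roulleau \cite{RR} proposed a way to keep it bounded. They mapped the lattice of the $\ZZ/3$-quotient of the Cartwright--Steger surface onto a Euclidean triangle group, and pulled back a chain of subgroups. This gives singular ball quotients $X_n$ whose resolutions lie on $K^2=9\chi-18$ for $n>1$. They computed that $\tilde X_1,\ldots,\tilde X_5$ are simply connected and conjectured that all $\tilde X_n$ are.

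In this paper we apply their idea to another lattice and to a crystallographic group of rank four. Here the fundamental group can be computed along the whole tower.

\begin{theorem}\label{main}
For every integer $n>1$ prime to $6$ there are quotients $Y_n$, $Z_n$ of $\BB$ by cocompact lattices, whose minimal resolutions $\tilde Y_n$, $\tilde Z_n$ are minimal surfaces of general type with
\begin{itemize}
\item[a)] $\pi_1(\tilde Y_n)=1$,\quad $\chi(\tilde Y_n)=(21n^4+11)/8$,\quad $K^2=9\chi-26$;
\item[b)] $\pi_1(\tilde Z_n)=\ZZ/3$,\quad $\chi(\tilde Z_n)=(21n^4+3)/8$,\quad $K^2=9\chi-14$.
\end{itemize}
If $m$ divides $n$, inclusions of lattices give coverings $Y_n\to Y_m$ and $Z_n\to Z_m$.
\end{theorem}

\begin{corollary}\label{sympl}
For the same $n$ there is a closed, simply connected, minimal symplectic $4$-manifold with $\chi_h=(21n^4+11)/8$ and $c_1^2=9\chi_h-14$.
\end{corollary}

By a), the phenomenon predicted in \cite{RR} does occur: there is an infinite tower of simply connected singular ball quotients on a line parallel to $K^2=9\chi$. By b), there are infinitely many surfaces with finite fundamental group on a line closer than that of the conjecture. We do not decide the conjecture for the particular surfaces $X_n$. Unlike the lattices of \cite{RR}, ours contain complex reflections, whose mirrors give a single curve in the quotient.

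Our starting point is a covering of an abelian surface branched along elliptic curves, in the manner of Hirzebruch and H\"ofer \cite{H,BHH}. The lattice comes from Livn\'e's group with weights $(4,5,5,5,5)/12$ (see \cite{L,DM,P}), and we claim no novelty for it; the facts we need are proved directly. Ball quotients were related to affine reflection groups in a similar way by Deraux \cite{D}; see also \cite{KRR}.

\section{A lattice with a crystallographic quotient}

\subsection{The orbifold}

Let $\Lambda=\{(z_1,z_2)\in\ZZ[i]^2: z_1\equiv z_2 \bmod (1+i)\}$, and let $\lambda_1,\ldots,\lambda_6$ be the forms
\[
z_1,\qquad z_2,\qquad (z_1+i^pz_2)/(1+i)\quad (p=0,1,2,3).
\]
Each maps $\Lambda$ onto $\ZZ[i]$, their kernels form three orthogonal pairs, and
\begin{equation}\label{sums}
\sum_q|\lambda_q(z)|^2=3(|z_1|^2+|z_2|^2),\qquad \sum_q\lambda_q(z)^4=0 .
\end{equation}
Let $\cA$ be the arrangement of all lines $\lambda_q=\alpha$, $\alpha\in\ZZ[i]$. Six lines pass through each point of $\Lambda$. The other multiple points are crossings of two orthogonal lines, and they form the set $(1+i)^{-1}\Lambda\setminus\Lambda$.

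Let $V$ be the blowup of $\CC^2$ at $\Lambda$, regarded as an orbifold with weight $3$ along the strict transforms of the lines. Its fundamental group $M$ is the quotient of $\pi_1(\CC^2\setminus\cA)$ by the cubes of the meridians of the lines and by the loops around the exceptional curves.

\begin{proposition}\label{unif}
The orbifold $V/\Lambda$ has $c_1^2=7$ and $c_2=7/3$, and $V=\BB/M$.
\end{proposition}

\begin{proof}
The image $T$ of $\cA$ in $\CC^2/\Lambda$ consists of six elliptic curves, with one sixfold point and three nodes, and $T^2=36$. Let $E$ be the exceptional curve and $\tilde T=T-6E$. The orbifold canonical class is $E+\frac23\tilde T=\frac23T-3E$. It has square $7$, degree $3$ on $E$ and degree $1$ on each component of $\tilde T$, so it is ample. Moreover $c_2=1+\frac23\cdot6-\frac89\cdot3=\frac73$.

Write $\tilde T=\tilde T'+\tilde T''$, separating each orthogonal pair. On $V/3\Lambda$ the pullbacks of these two smooth divisors are divisible by $3$. Taking cube roots gives a smooth surface with ample canonical class and $c_1^2=3c_2$, which is a ball quotient by Yau's theorem \cite{Y}.
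\end{proof}

\subsection{Three reflections}

Let $\bar r,\bar s,\bar t$ be the affine unitary reflections with multiplier $i$ in the lines $z_2=0$, $z_1=z_2$, $z_1=1$. The first two satisfy the braid relation and generate the Shephard--Todd group no.~8, which we call $W_0$. It has order $96$, preserves $\Lambda$, and permutes the $24$ forms $i^p\lambda_q$ transitively. Its centre is generated by the scalar $(\bar r\bar s)^3=i$, and its reflections are the conjugates of the nontrivial powers of $\bar r$. The group $W_0/\langle i\rangle\cong S_4$ acts on $\PP^1$ by the rotations of the octahedron whose vertices are the six directions of $\cA$.

Let $\Gamma\subset PU(2,1)$ be the group of all lifts of elements of $\Lambda\rtimes W_0$. It is a cocompact lattice, and $\Gamma/M=\Lambda\rtimes W_0$.

The open real triangle with vertices $(0,0),(1,0),(1,1)$ misses $\cA$; fix a lift of it to $\BB$. Let $r,s,t\in\Gamma$ be the lifts of $\bar r,\bar s,\bar t$ that rotate by $2\pi/12$ around its sides. At the node $(1,0)$ we see that $rt=tr$.

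The vertex $(0,0)$ determines a disc $\DD\subset\BB$ lying over an exceptional curve. Let $B\subset\Gamma$ be its stabilizer. Then $B/(M\cap B)=W_0$, and $M\cap B$ is the orbifold group of $\PP^1$ with six points of order $3$. So $B$ acts on $\DD$ as the $(2,3,12)$ triangle group, and the kernel of this action maps isomorphically onto $\langle i\rangle$. The elements $r,s$ act as rotations about two adjacent vertices of order $12$. Hence they generate the triangle group and satisfy $rsr=srs$ on $\DD$. This relation also holds in $W_0$, so it holds in $B$. Put
\[
\iota=rsr,\qquad j=\iota^2=(rs)^3=rs^2rs^2 .
\]
Then $j$ has order $4$ and is central in $B=\langle r,\iota\rangle$, and
\begin{equation}\label{triangle}
s=r^{-1}\iota r^{-1}=\iota r\iota^{-1},\qquad B/\langle j\rangle=\langle r,\iota\mid r^{12},\ \iota^2,\ (r\iota)^3\rangle .
\end{equation}
In the same way, the vertex $(1,1)$ shows that $sts=tst$, and that $j'=st^2st^2$ has order $4$ and commutes with $s$ and $t$.

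Write $g*x=gxg^{-1}$, and set
\[
d=r^4,\qquad e=t^4,\qquad f=t^{-1}j*e,\qquad \bar f=tj^{-1}*e .
\]
These are meridians of the lines $z_2=0$, $z_1=1$, $z_1=2+i$, $z_1=2-i$. All four commute with $r$. Let $\Sigma=MB$ be the preimage of $W_0$ in $\Gamma$, and let $\Sigma_1=\langle B,e\rangle\subset\Sigma$.

\begin{lemma}\label{braid}
Let $h=\iota r^{-2}e=r*(se)$ and $k=r^{-1}\iota e\iota^{-1}r=s*e$.
\begin{itemize}
\item[a)] The elements $h^4$ and $k$ commute.
\item[b)] The element $f$ commutes with some $v$ that is conjugate to $h^{-4}$ in $\Sigma_1$.
\end{itemize}
\end{lemma}

\begin{proof}
The braid relations give $s*r=r^{-1}*s$, $s*t=t^{-1}*s$ and $t^{-2}*s=(se)^{-1}j'$. So $t^{-2}*s^4=(se)^{-4}$, and $u=rt^{-1}s$ satisfies
\[
u*d=k,\qquad u*e=h^{-4}.
\]
Since $d$ and $e$ commute, a) follows.

As $f=t^{-1}jj'*e$, it commutes with $v=t^{-1}jj'*d$. We have
\[
j'*d=sr^{-1}t^2*s^4=sr^{-1}e*(se)^{-4},
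\]
which is conjugate to $h^{-4}$ in $\Sigma_1$. Using $jsr^{-1}=rsr^3s$ and $st^2*s=t^{-2}*s$, we get
\[
v=t^{-1}rsr^3st^2*s^4=ur^3t^{-2}*s^4=u\,de^{-1}t^2s*d=kh^4\,ut^2s*d=kh^4r*(j'*d).\qedhere
\]
\end{proof}

\subsection{Generators of $\Sigma$}

\begin{proposition}\label{gen}
The group $\Sigma$ is generated by $\Sigma_1$, $f$ and $\bar f$. Moreover there is $g\in\Sigma_1$ such that $\bar fgf\in\Sigma_1$ and $g*d$ is a meridian of a line parallel to neither coordinate axis.
\end{proposition}

\begin{proof}
For a convex set $U=\{|\lambda_q|<R_q,\ q=1,\ldots,6\}$, let $M(U)$ be the image of $\pi_1(U\setminus\cA)$ in $M$. For small radii it is $M\cap B$. Increase the radii one at a time, keeping them close to each other, in such a way that at any moment at most one of them is the modulus of a Gaussian integer.

Cover $\partial U$ by small balls. By convexity and van Kampen's theorem, a slight enlargement of $U$ adds to $M(U)$ only the local fundamental groups at points $P\in\partial U$, joined to the base point inside $U$. If all lines through $P$ meet $U$, then $P\notin\Lambda$. The local group is then abelian and is generated by meridians that can be moved into $U$, so nothing is added.

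Suppose now that $R_q=|\alpha|$, so that the line $L=\{\lambda_q=\alpha\}$ touches $U$. Call the convex open subset of $L$ defined by the five other inequalities its \emph{face}. The meridians of $L$ reached from $U$ at general points of the face are all conjugate under $M(U)$, because a path in the face can be pushed into $U$. At a point $P\in\Lambda\cap L\cap\partial U$, which necessarily lies in the face, a nearby line parallel to $L$ meets the five other lines through $P$ inside $U$. Their meridians generate the local group in $M$, since the product of all six is trivial. Consequently $L$ contributes at most one new generator, and it contributes none if its face contains a point of $\Lambda$.

By symmetry let $L=\{z_1=\alpha\}$. If $1+i$ divides $\alpha$, the face contains $(\alpha,0)\in\Lambda$. Otherwise $(\alpha,1)\in\Lambda$, and this point is in the face when $|\alpha|\geq3$, because then $(|\alpha|+1)/\sqrt2<|\alpha|$. Up to units, only $\alpha=1,\ 2+i,\ 2-i$ remain.

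Let $I$ be the lifted side of the triangle that lies over $[0,1]$ in the axis $z_2=0$. It leads from $\DD$ to the mirror of $e$. The arcs $I$, $t^{-1}I$, $t^{-1}jI$ form a path from $\DD$ to the mirror of $f$, lying over the broken line $0,\,1,\,1+i,\,2+i$. Likewise $I$, $tI$, $tj^{-1}I$ lead to the mirror of $\bar f$. So the new generators can be taken to be $B$-conjugates of $e,f,\bar f$. This proves the first assertion. It also shows that $M(U)\subset\Sigma_1$ when all $R_q=\sqrt5$.

For this last $U$, consider $P=(2+i,1)\in\Lambda$. Four of the lines through $P$ meet $U$. The other two are $z_1=2+i$ and $(z_1+z_2)/(1+i)=2-i$, and they are not orthogonal. In suitable affine coordinates centred at $P$, these two lines are $x=0$ and $y=0$, and $U$ is given locally by $|1+x|<1$, $|1+y|<1$. The complex directions $x/y$ that enter $U$ are those outside the arc $[-\infty,0]$. A loop closely surrounding this arc therefore represents an element of $M(U)$. This element is the product of meridians of the two lines, reached from $U$ along one side of the arc, and the choice of side determines the order of the factors. Hence $(g_1*\bar f)(g_2*f)\in\Sigma_1$ for some $g_1,g_2\in\Sigma_1$. Take $g=g_1^{-1}g_2$. It does not preserve the pair of coordinate directions, since $g_1$ and $g_2$ send this pair to different orthogonal pairs.
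\end{proof}

\section{Geometric construction of the towers}

We treat the two towers together. Case I will give $Y_n$ and case II will give $Z_n$.

\subsection{Two permutation actions}

Let $H=\langle a\rangle\cong\ZZ/3$ in case I, and $H=\langle a,b\rangle\cong(\ZZ/3)^2$ with $c=ab$ in case II. Define an involution $m\mapsto m\iota$ of $\ZZ/12$ and elements $\ell_m\in H$ by the table
\begin{equation}\label{table}
\setlength{\arraycolsep}{3.5pt}
\begin{array}{cc|cccccccccccc}
&m&0&1&2&3&4&5&6&7&8&9&10&11\\ \hline
\text{I}&m\iota&1&0&2&11&5&4&10&7&9&8&6&3\\
&\ell_m&1&1&1&1&a&a^{-1}&a^{-1}&1&a^{-1}&a&a&1\\ \hline
\text{II}&m\iota&9&4&2&3&1&8&10&11&5&0&6&7\\
&\ell_m&c&1&1&1&1&c&a&b^{-1}&c^{-1}&c^{-1}&a^{-1}&b
\end{array}
\end{equation}
On $\Omega=\ZZ/12\times H$ put $(m,x)r=(m+1,x)$ and $(m,x)\iota=(m\iota,x\ell_m)$. On $\ZZ/12$, the permutation $r\iota$ is
\begin{align*}
\text{I}:&\quad(0)(4)(8)(1\ 2\ 11)(5\ 10\ 3)(9\ 6\ 7),\\
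\text{II}:&\quad(0\ 4\ 8)(1\ 2\ 3)(5\ 10\ 7)(9\ 6\ 11).
\end{align*}
The product of the $\ell_{m+1}$ along each $3$-cycle is $1$. By \eqref{triangle} we obtain a transitive right action of $B/\langle j\rangle$ on $\Omega$, commuting with $H$.

The residues of $m$ modulo $4$ divide $\Omega$ into four blocks $\Omega_0,\ldots,\Omega_3$, each an affine space under $Q=(4\ZZ/12\ZZ)\times H$. Since $\ell_m\ell_{m+4}\ell_{m+8}=1$, the group $B$ permutes the blocks by affine maps. So $M\cap B$, which is the normal closure of $d$ in $B$, acts on each block by translations, and it does so transitively.

There is a homomorphism from $M$ to the abelianization of $M\cap B$ that sends a meridian of any line to the meridian of the parallel line through $0$. Through it we extend the action on $\Omega$ to $\Sigma$. Then $e$, $f$ and $\bar f$ all act as $s^2*d=\iota r^2\iota^{-1}*d$. They commute with $r$, and following the point $(0,1)$ through the table gives
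\begin{equation}\label{e}
(m,x)e=(m-4,\,xa)\ \text{ in case I},\qquad (m,x)e=(m-4,\,xa^{-1}b)\ \text{ in case II}.
\end{equation}

The blocks are permuted through $W_0/\langle i\rangle\cong S_4$, with $r$ acting as a $4$-cycle. Let $F\subset W_0$ be the stabilizer of $\Omega_0$. It has order $24$, and $F/\langle i\rangle\cong S_3$ permutes the six directions simply transitively. It contains no reflection, so it acts freely on $\CC^2\setminus\{0\}$. Thus $F=\langle\omega\rangle\rtimes\ZZ/8$, where $1+\omega+\omega^2=0$.

Let $M_0$ be the kernel of the surjection $M\to Q$ given by the action on $\Omega_0$. It is normal in the preimage of $\Lambda\rtimes F$. The induced action of $\Lambda\rtimes\langle i\rangle$ on $Q$ is trivial. The element $\omega$ acts trivially on $H$ and on $Q/H$, so $1+\omega+\omega^2=(1-\omega)^2$ annihilates $Q$.

\subsection{The construction}

For $n$ prime to $6$, let $\Lambda_n=n(1-\omega)\Lambda$. This is an $F$-invariant lattice of index $9n^4$ in $\Lambda$. Since $\Lambda_1\supsetneq3\Lambda$ and $F$ is transitive on the directions, $\lambda_q(\Lambda_n)=n\ZZ[i]$ for all $q$. Let $\Gamma_n\subset\Gamma$ be the preimage of $\Lambda_n\rtimes F$.

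\begin{lemma}\label{split}
a) We have $\Gamma_n/M_0=\Lambda_n^-\rtimes\big((\Gamma_n\cap\Sigma)/M_0\big)$, where $\Lambda_n^-\cong\Lambda_n$ consists of the lifts of translations that are inverted by $j^2$.

b) There is a homomorphism $\psi:\Gamma\to\ZZ/3$ with $\psi(r)=1$ and $\psi(\iota)=0$.
\end{lemma}

\begin{proof}
a) Modulo $M_0$, the preimage of $\Lambda$ is a central extension of $\Lambda$ by $Q$. Let $\beta$ be its commutator form, which is $F$-equivariant, and consider the quadratic map $\nu(w)=\beta(w,iw)$. The parallelogram law and $w+\omega w=-\omega^2w$ give
\[
\nu(w-\omega w)=2\nu(w)+2\nu(\omega w)-\nu(\omega^2w)=-(1+\omega+\omega^2)\nu(w)=0 .
\]
As $\Lambda_1/3\Lambda$ is one-dimensional over $\ZZ[i]/3$, the form $\beta$ vanishes on $\Lambda_1$. So the extension of $\Lambda_n$ is abelian. The element $j^2$ acts on it, as $1$ on the group $Q$ of odd order and as $-1$ on $\Lambda_n$. Hence the extension equals $Q\times\Lambda_n^-$. The factor $\Lambda_n^-$ is normal because $j$ is central in $B$.

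b) In case II, the function $(m,a^xb^y)\mapsto m-x+y \bmod 3$ is increased by $1$ under $r$ and is preserved by $\iota$. This defines $\psi$ on $\Sigma$, with value $1$ on all meridians. Consider the central extension of $\Lambda$ by $\ZZ/3$ given by $\psi|_M$. The commutator of two translations is, up to sign, the intersection number of $\cA$ with a general translate of the parallelogram they span. This is $\sum_q\operatorname{Im}\big(\overline{\lambda_q(w)}\lambda_q(w')\big)$, which is a multiple of $3$ by \eqref{sums}. As in a), the extension splits canonically, and $\psi$ extends to $\Gamma$.
\end{proof}

Let $\Gamma_n$ act on $\Omega_0$ with $\Lambda_n^-$ acting trivially. Let $G_n'$ be the stabilizer of the subset $\{0\}\times H$. It acts on this subset through a surjection $\theta:G_n'\to H$. We define
\begin{align*}
\text{I}:&\quad G_n=\ker\theta, & Y_n&=\BB/G_n;\\
\text{II}:&\quad G_n=\theta^{-1}\langle c\rangle=G_n'\cap\ker\psi, & Z_n&=\BB/G_n.
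\end{align*}
Clearly $G_n\subset G_m$ if $m$ divides $n$.

The group $G_n$ maps onto $\Lambda_n\rtimes F$. Let $\Pi_n$ be the kernel of $G_n\to F$, and put $S_n=\BB/\Pi_n$, so that $\BB/G_n=S_n/F$. The covering $S_n\to V/\Lambda_n$ is Galois with group $(\ZZ/3)^2$, namely $Q$ in case I and $Q/\langle c\rangle$ in case II. By \eqref{e}, the images of $d$ and $e$ form a basis of this group. Applying $\omega$, the same holds for the meridians of any two orthogonal lines. Hence $\Pi_n$ is torsion free, and by Proposition~\ref{unif}
\[
K_{S_n}^2=567n^4,\qquad c_2(S_n)=189n^4 .
\]
The preimage $C\subset S_n$ of the exceptional curve over $0$ is connected. It has genus $10$, with $C^2=-9$ and $K_{S_n}C=27$.

\subsection{The invariants}

\begin{proposition}\label{invs}
For $n>1$, the surfaces $\tilde Y_n$ and $\tilde Z_n$ are minimal of general type, with $\chi$ and $K^2$ as in Theorem~\ref{main}. In case II, the group $G_n$ has no element of order $3$, and $C$ gives a smooth elliptic curve $\bar C\subset\tilde Z_n$ of square $-9$ that meets a $(-2)$-curve transversally in one point.
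\end{proposition}

\begin{proof}
The points of $\CC^2/\Lambda_n$ with nontrivial stabilizer in $F$ form four orbits. As $[\Lambda:\Lambda_n]$ is odd, the points of order $2$ map bijectively to those of $\CC^2/\Lambda$.

\emph{The origin.} The scalar $i$ fixes $C$ pointwise. The points of $C/F$ with larger isotropy correspond to the fixed points of $\iota$ and of $r\iota$ on the $36$ cosets of $G_n\cap B$ in $B$. By \eqref{table}, $\iota$ has six. At each of them it acts by $-1$ along $C$ and by a primitive $8$th root of unity in the normal direction, so we get six nodes. The element $r\iota$ has three fixed points in case I and none in case II. The eigenvalues of $\omega$ are the two primitive cube roots of unity, so $\omega$ acts as a scalar at its fixed points on the blowup. These points give singularities $\frac13(1,1)$.

\emph{Three points with stabilizer $\ZZ/8$.} They are nodes of the arrangement, and each has one preimage in $S_n$. A generator of the stabilizer exchanges the two branches. We get one singularity $\frac18(1,5)$.

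\emph{Twelve points with stabilizer $\pm1$.} Each lies on exactly one curve of the arrangement and has three preimages. The involution commutes with the Galois group, so it fixes all three. We get three nodes.

\emph{Eight points with stabilizer $\langle\omega\rangle$.} They are the nonzero points of $n\Lambda/\Lambda_n$, so they are blown up. They give some number $\mu'$ of singularities $\frac13(1,1)$. In case I, $\omega$ acts nontrivially on $Q$, so it fixes $0$ or $3$ points over each of its two eigendirections, and $\mu'\le6$. In case II we have $\mu'=0$. Indeed, an element of order $3$ of $G_n$ would have linear part $\omega^{\pm1}$ and would fix a point over $\Lambda$. It would then be conjugate in $\Gamma$ to an element of $(r\iota)^{\pm1}\langle j\rangle$, where $\psi\ne0$.

Let $\mu$ be the total number of points $\frac13(1,1)$. The fixed locus in $S_n$ has Euler number $-18+3$ for $\pm i$, Euler number $-18+3+36$ for $-1$, and Euler number $6+1$ for each of the twelve elements of order $8$. The elements of order divisible by $3$ contribute $16\mu$ in total. The resolution has $9+3+\mu$ exceptional curves. It lowers $K^2$ by $\frac12$ at the point $\frac18(1,5)$ and by $\frac13$ at each point $\frac13(1,1)$. Therefore the resolved surface has
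\begin{align*}
c_2&=\frac{189n^4+75+16\mu}{24}+12+\mu,\\
K^2&=\frac{(K_{S_n}-3C)^2}{24}-\frac12-\frac\mu3=\frac{189n^4-85}{8}-\frac\mu3 .
\end{align*}
Noether's formula gives $\chi=(21n^4+3)/8+\mu/9$. In case II, $\mu=0$. In case I, $3\le\mu\le9$, so $\mu=9$. The stated invariants follow.

The curve $C/F$ has square $-9\cdot16/24=-6$. By the Hurwitz formula, its strict transform is rational of square $-10$ in case I, and elliptic of square $-9$ in case II. It meets each of the six $(-2)$-curves over it transversally once.

It remains to prove minimality. In $\CC^2/\Lambda_n$ the arrangement has $n^2$ parallel curves in each direction. The one through $0$, call it $T_q$, contains the nine points of $n\Lambda/\Lambda_n$. Since $E+\frac23\tilde T=\frac12\tilde T+\frac16T$, the class $K_{S_n}-3C$ is numerically equivalent to
\[
\text{the pullback of }\Big(\tfrac12\tilde T+\tfrac{n^2}6\sum_qT_q\Big),\ \text{ minus } 3C .
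\]
This divisor is effective. At the points over $\frac18(1,5)$ it contains both branches with coefficient at least $\frac32$. At the points over $\frac13(1,1)$ it contains the preimage of the exceptional curve with coefficient at least $n^2-3\ge22$. These coefficients more than compensate for the discrepancies. So the canonical class of the resolution is numerically effective, with support in the resolution curves and the images of the curves over $\tilde T$ and $E$. A $(-1)$-curve would have to be one of these.

A curve over a component of $\tilde T$ has an automorphism of order $3$ with $9n^2$ fixed points. This automorphism descends to the quotient of the curve by its stabilizer, which lies in $\langle i\rangle$, so that quotient is not rational. The curves over $E$ other than $C$ have images of genus $10$ or $2$. Hence there is no $(-1)$-curve. Since $K^2>0$, the surface is of general type.
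\end{proof}

\section{The fundamental groups}

Let $N$ be the subgroup of $G_n$ generated by its elements of finite order. By Armstrong's theorem \cite{A}, $\pi_1(\BB/G_n)=G_n/N$, and resolving quotient singularities does not change this group. The subgroup $N$ is normal in $G_n'$. We shall compute
\[
\Delta=G_n'/N .
\]
The map $\theta$ factors through $\Delta$: in case I by definition, and in case II because $G_n$ has no $3$-torsion. We must show that $\theta:\Delta\to H$ is an isomorphism. We first prove that $\Delta$ is a finite $3$-group, using only relations in $\Sigma$, which do not depend on $n$.

\subsection{Generators}

The group $N$ contains $r^2\iota r^{-2}$, whose linear part has order $8$ and normally generates $F$. So the image of $N$ in $\Lambda_n\rtimes F$ contains $F$ and $2\Lambda_n+(1-\omega)\Lambda_n=\Lambda_n$. Hence $G_n'\cap\Sigma$, which is the stabilizer of $0\in\ZZ/12$ in $\Sigma$, maps onto $\Delta$.

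For $m\in\ZZ/12$ and $x\in\Sigma$, let $[m,x]\in\Delta$ be the class of $r^mxr^{-mx}$, where $mx$ is the image of $m$ under $x$. Then
\[
[m,xy]=[m,x]\,[mx,y],\qquad [m,r]=[m,j]=1,
\]
and $\theta[m,x]$ is the $H$-coordinate of $(m,1)x$.

We have $[m,\iota][m\iota,\iota]=1$. The product of the $[m+1,\iota]$ along each $3$-cycle of $r\iota$ is $1$, and $[m+1,\iota]^3=1$ at each fixed point of $r\iota$. Further, $[m,\iota]=1$ if $m\iota=m$, and $[1,\iota]=1$ in case I, because these classes come from torsion elements of $G_n$. Solving these relations gives
\[
[m,\iota]=\ell_m\quad\text{as in \eqref{table}},
\]
where from now on $a$, $b$ and $c=ab$ denote elements of $\Delta$. They satisfy $a^3=1$ in case I and $ab=ba$ in case II.

Since $e,f,\bar f$ have order $3$ and commute with $r$, the elements
\[
z=[m,e],\qquad \varphi=[m,f],\qquad \bar\varphi=[m,\bar f]
\]
do not depend on $m$, and their cubes are trivial. Let $\Delta_1$ be the subgroup generated by $z$ and the $\ell_m$. It contains $[m,x]$ for all $x\in\Sigma_1$. By Proposition~\ref{gen} and Schreier's lemma, $\Delta=\langle\Delta_1,\varphi,\bar\varphi\rangle$.

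\subsection{Finiteness}

\begin{proposition}\label{first}
The group $\Delta_1$ is a finite $3$-group.
\end{proposition}

\begin{proof}
For the elements of Lemma~\ref{braid} we have
\[
mh=m\iota+6,\qquad [m,h]=\ell_mz,\qquad [m,k]=\ell_{m-1}\,z\,\ell_{(m-1)\iota-4}.
\]
For each $m$ used below, $mh^4$ and $mk$ are the same element $m'$. Lemma~\ref{braid}~a) then gives
\[
[m,h^4]\cdot[m',k]=[m,k]\cdot[m',h^4].
\]

\emph{Case I.} Take $m=0$. Under $h$ we have $0\to7\to1\to6\to4\to11\to9\to2\to8$. So $m'=4$, and the relation reads
\[
z^3a^{-1}z\cdot z=z\cdot az^2az^2 .
\]
Thus $zaz^{-1}=a^{-2}=a$, and $\Delta_1$ is a quotient of $(\ZZ/3)^2$.

\emph{Case II.} Now $h$ acts as the cycle $(11\ 1\ 10\ 0\ 3\ 9\ 6\ 4\ 7\ 5\ 2\ 8)$. For $(m,m')=(3,7),\ (10,6),\ (4,8)$ we obtain
\begin{align*}
zc^{-1}zaz^2\cdot aza&=za^{-1}\cdot b^{-1}zcz^2c^{-1}z,\\
a^{-1}zcz^2c^{-1}z\cdot cz&=c^{-1}zc^{-1}\cdot az^2b^{-1}zcz,\\
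zb^{-1}zcz^2\cdot b^{-1}zb^{-1}&=zb\cdot c^{-1}zbz^2a^{-1}z .
\end{align*}
Write $x_1=z^{-1}xz$. After cancellation, and conjugation of the second relation by $z$, these become
\begin{align}
a_1a&=bc_1^{-1},\label{r1}\\
ca_1^{-1}&=b_1^{-1}b^{-1},\label{r2}\\
b_1^{-1}c\,b_1^{-1}b^{-1}&=a_1^{-1}ba_1^{-1}.\label{r3}
\end{align}
Substituting \eqref{r2} into \eqref{r3} gives $b_1^{-1}c^2=a_1^{-1}b$, that is,
\[
\kappa:=a^2b=b_1a_1^{-1}.
\]
So $\kappa$ commutes with $a,b,a_1,b_1$. Eliminating $b$ and $b_1$, the relations \eqref{r1} and \eqref{r2} become
\[
a_1a=a^{-2}a_1^{-2},\qquad \kappa^3a^{-1}a_1^{-1}=a_1^{-1}a^2 .
\]
Together they give $\kappa^3a_1^3=1$, which says $b_1^3=1$. Hence $b^3=1$ and $a_1^3=\kappa^{-3}=a^{-6}$. The first relation now reads $a_1aa_1^{-1}=a^4$. Since $a^6$ commutes with $a_1$, we have $a^{18}=1$. Since $a_1^3$ commutes with $a$, we have $a^{63}=1$. Thus $a^9=1$ and $a_1^3=a^3$, so $a^3$ is central in $\Delta_1$.

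Modulo $a^3$, the elements $a,b,a_1,b_1$ commute and have trivial cubes. Conjugating by $z$, we see that the normal closure of $a$ and $b$ in $\Delta_1/\langle a^3\rangle$ is a finite elementary abelian $3$-group. Its index divides $3$.
\end{proof}

\begin{proposition}\label{second}
The group $\Delta$ is a finite $3$-group.
\end{proposition}

\begin{proof}
Let $g$ be as in Proposition~\ref{gen}. Then $\bar\varphi\,[m,g]\,\varphi\in\Delta_1$ for all $m$. Hence $\Delta=\langle\Delta_1,\varphi\rangle$, and the subgroup
\[
\Delta_2=\Delta_1\cap\varphi\Delta_1\varphi^{-1}
\]
contains all the elements $[m,g]^{-1}[m',g]$. By Lemma~\ref{braid}~b), $[m,v]\varphi=\varphi[m-4,v]$, so $\Delta_2$ also contains $[m,v]$. It suffices to show that $\Delta_2=\Delta_1$, for then $\varphi$ normalizes $\Delta_1$. As $\Delta_1$ is a finite $3$-group, we need only prove that a homomorphism $\xi:\Delta_1\to\ZZ/3$ vanishing on $\Delta_2$ is zero.

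Write $\xi=\xi_0\theta+\epsilon$, where $\xi_0$ is a character of $H$ and $\epsilon$ vanishes on the $\ell_m$. If $x$ is a word in $r,\iota,e$, then $\epsilon[m,x]$ is $\epsilon(z)$ times the exponent sum of $e$ in $x$, which is independent of $m$. Since $\xi[m,g]$ is independent of $m$, so is $\xi_0\theta[m,g]$. Therefore $\xi_0\theta[m,g*d]=0$ for all $m$.

By the choice of $g$, the meridian $g*d$ acts on $\Omega$ as $r^p\iota*d=r^p*s^4$ does, for some $p$. It follows that $\xi_0\theta(\ell_{m+4})=\xi_0\theta(\ell_m)$ for all $m$. Taking $m=2,3$ in \eqref{table} gives $\xi_0=0$. Finally $0=\xi[m,v]=-4\epsilon(z)$, so $\xi=0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We claim that the $\ell_m$ generate $\Delta$. By Proposition~\ref{second}, it is enough to show that a homomorphism $\xi:\Delta\to\ZZ/3$ vanishing on them is zero.

For such a $\xi$, the value $\xi[m,x]$ is independent of $m$ when $x$ is one of the generators $r,\iota,e,f,\bar f$. So $x\mapsto\xi[m,x]$ is a homomorphism $\Sigma\to\ZZ/3$ vanishing on $B$. Its restriction to $M$ is $B$-invariant and vanishes on $M\cap B$. A character of $M$ with these two properties is the same thing as a function $\phi:\ZZ[i]\to\ZZ/3$, giving its value on the meridians of the lines $\lambda_q=\alpha$, such that
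\[
\phi(0)=0,\qquad\phi(i\alpha)=\phi(\alpha),\qquad \sum_q\phi(\lambda_q(P))=0\quad\text{for all }P\in\Lambda .
\]
By Proposition~\ref{gen}, such a function is determined by $\phi(1)$ and $\phi(2+i)$. By \eqref{sums}, the reductions modulo $3$ of the integer-valued functions
\[
|\alpha|^2=x^2+y^2,\qquad \tfrac1{24}\operatorname{Im}(\alpha^4)=\tfrac16xy(x^2-y^2)\qquad(\alpha=x+iy)
\]
are solutions. Their values at $(1,\,2+i)$ are $(1,5)$ and $(0,1)$, so they span all solutions. Hence the function $\phi$ attached to $\xi$ is periodic under $9\ZZ[i]$.

On the other hand, the quotient of meridians of the parallel lines $z_1=\alpha$ and $z_1=0$ lies in $M_0\subset G_n'$. The value of $\xi$ on it is unchanged under conjugation by a lift to $G_n'$ of a translation in $\Lambda_n$. Thus
\[
\phi(\alpha+p)-\phi(p)=\phi(\alpha)\qquad\text{for all }p\in n\ZZ[i].
\]
Taking $\alpha=-p$ gives $2\phi(p)=0$, so $\phi$ is also periodic under $n\ZZ[i]$. As $n$ is prime to $3$, we get $\phi=0$, and so $\xi=0$. This proves the claim.

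In case I, $\Delta=\langle a\rangle$ with $a^3=1$. In case II, $\Delta=\langle a,b\rangle$ is abelian; we know that $b^3=1$, and \eqref{r1} now gives $a^3=1$. In both cases the surjection $\theta:\Delta\to H$ is an isomorphism. Therefore
\[
\pi_1(\tilde Y_n)=1,\qquad \pi_1(\tilde Z_n)=\langle c\rangle\cong\ZZ/3 .
\]
Together with Proposition~\ref{invs}, this proves Theorem~\ref{main}.\qed

\section{Conclusion}

The smooth ball quotients $S_n$ have given two towers whose fundamental groups are known at every stage. In the second tower, the remaining group $\ZZ/3$ is carried by the elliptic curve $\bar C$ of Proposition~\ref{invs}, because its generator $c=[0,\iota]$ is represented by an element of $G_n\cap B$. This allows us to remove it by a symplectic operation.

\begin{proof}[Proof of Corollary \ref{sympl}]
The curve $\bar C\subset\tilde Z_n$ has square $-9$, and a smooth cubic in $\PP^2$ has square $9$. Form Gompf's symplectic sum \cite{G} of $\tilde Z_n$ and $\PP^2$ along these tori. Its Euler number exceeds that of $\tilde Z_n$ by $3$, and its signature exceeds that of $\tilde Z_n$ by $1$. So $c_1^2$ increases by $9$ and $\chi_h$ by $1$.

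A meridian of $\bar C$ bounds a disc in a $(-2)$-curve. Hence the complement of $\bar C$ has fundamental group $\ZZ/3$, generated by a loop in the boundary of a tubular neighbourhood. By Zariski's theorem, the fundamental group of the complement of the cubic is generated by a meridian, so it maps trivially to the sum. Then every loop in the common boundary is trivial in the sum, which is simply connected by van Kampen's theorem.

By Usher's theorem \cite{U}, a sum of minimal symplectic $4$-manifolds along a surface of positive genus is minimal if neither summand is a sphere bundle with that surface as a section. This applies here.
\end{proof}

\begin{remark}
We do not know whether these symplectic manifolds carry a complex structure. We also do not know the least $k$ for which the line $K^2=9\chi-k$ contains simply connected complex surfaces with unbounded $\chi$. The conjecture of \textup{\cite{RR}} would give $k\le18$. If one asks only for a finite fundamental group, Theorem~\textup{\ref{main}} gives $k\le14$.
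\end{remark}

\end{document}
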